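\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\sfC}{\mathsf C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\rmd}{{\rm d}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmi}{{\rm i}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{The Speed of a Quantum Particle on the Bethe Lattice\\
and its Vanishing at the Mobility Edge}
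\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study transport in the Anderson model on a regular tree of any degree. For every potential with a bounded density, we show that wave packets have a deterministic asymptotic speed $v(E)$, and we give a formula for it. For smooth positive densities we then find the order of $v(E)$ up to the mobility edge. In the Cauchy case, at distance $\delta$ from the transition near the band centre, it is $\delta^{-3/2}\exp(-q/\sqrt\delta)$, which is the law predicted by Efetov, Zirnbauer, Mirlin and Fyodorov. The mechanism resembles the one that Cortines, Hartung and Louidor found in the clusters of branching Brownian motion: the relevant mean is produced by rare returns of a spine to a barrier which repels it.
\end{abstract}

\section{Introduction and Results}
\subsection{Setup and state of the art}
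We begin with the model and with what is known about its dynamics. Fix $K\ge2$ and let $\bbT$ be the tree in which every vertex has $K+1$ neighbours. Write $|x|$ for the distance of $x$ from a fixed vertex $o$. Given i.i.d.\ variables $(V_x)_{x\in\bbT}$ with a bounded density $\rho$, the {\em Anderson Hamiltonian} is the self-adjoint operator on $\ell^2(\bbT)$ given by
\[
(H\Psi)(x):=\sum_{y\sim x}\Psi(y)+V_x\Psi(x)\,.
\]
For $z=E+\rmi\eta$ with $\eta>0$, let $G(x,y):=\jp{\delta_x,(H-z)^{-1}\delta_y}$ and $G_x:=G(x,x)$. Let $e=(x,y)$ be an oriented edge and $\bar e=(y,x)$ its reversal. Removing $e$ leaves $y$ in a subtree, which we call the subtree {\em beyond} $e$. Denote by $\Gamma_e=\Gamma_{xy}$ the Green function at $y$ of the restriction of $H$ to this subtree. Then
\begin{equation}\label{e:rec}
-\frac1{\Gamma_{xy}}=z-V_y+\sum_{y'\sim y,\,y'\ne x}\Gamma_{yy'}\,,
\qquad
-\frac1{G_y}=z-V_y+\sum_{y'\sim y}\Gamma_{yy'}\,.
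\end{equation}
We set $b_e:=\Im\Gamma_e$ and $B_e:=\Im(-1/\Gamma_e)$, so that $b_e=|\Gamma_e|^2B_e$.

For Lebesgue-almost every $E$, all $\Gamma_e$ and $G_x$ almost surely have finite non-zero limits as $\eta\downarrow0$. We call such $E$ {\em admissible}, and $\eta=0$ refers to these limits. At $\eta=0$, \eqref{e:rec} gives $\bbP(b_e=0)=\bbP(b_e=0)^K$. The {\em extended phase} $\Sigma$ is the set of admissible $E$ at which $b_e>0$ almost surely. It is an essential support of the absolutely continuous spectrum, and its boundary points are the {\em mobility edges}.

The study of this model goes back to Abou-Chacra, Anderson and Thouless~\cite{AAT}. Localization at strong disorder was proved in~\cite{AM}, and the existence of an extended phase by Klein~\cite{K98}. Aizenman and Warzel~\cite{AW13} found nearly complementary criteria for the two phases. Aggarwal and Lopatto~\cite{AL}, following Bapst~\cite{Bap}, established sharp mobility edges for large $K$. See also~\cite{DS,LL} and the review~\cite{PVT}.

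Less is known about the evolution $\rme^{-\rmi tH}$. Klein~\cite{K96} showed that at weak disorder the mean square displacement is of order $t^2$ along a sequence of times. Aizenman and Warzel~\cite{AW12} showed that, after averaging over time, absolutely continuous states travel a distance of order $t$. These are bounds, and they do not say whether the particle has a speed.

The behaviour of transport at the transition is the subject of a classical prediction. Zirnbauer~\cite{Z} and Efetov~\cite{Ef} for the $\sigma$-model, and Mirlin and Fyodorov~\cite{MF} for the Anderson model, argued that the transport coefficient does not vanish like a power. At distance $\delta$ from the transition it should be of order
\begin{equation}\label{e:pred}
\delta^{-3/2}\exp\big(-q/\sqrt\delta\,\big)\,,\qquad q>0\,;
\end{equation}
see also~\cite{EM}. These authors call it the diffusion coefficient, since the distance on a tree plays the role of the squared distance on a high-dimensional lattice. In terms of $|x|$ it is a speed. The closest rigorous result that we know of is due to Poudevigne and Wildemann~\cite{PW} and concerns a different model, the $\bbH^{2|2}$-model on a tree. They place its order parameter between $\rme^{c/\sqrt\delta}$ and $\rme^{C/\sqrt\delta}$.

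The present paper proves that the speed exists, and that it obeys~\eqref{e:pred} with the power-law factor included.

\subsection{New results}
Define the {\em transmission} and the {\em dwell time} of an edge $e=(x,y)$ by
\begin{equation}\label{e:T}
\cT_e:=\frac{b_eb_{\bar e}}{|1-\Gamma_e\Gamma_{\bar e}|^2}=|G_y|^2\,b_{\bar e}B_e\,,
\qquad \tau_e:=\frac1{B_e}\,.
\end{equation}
We have $\cT_e=\cT_{\bar e}$. Also $\cT_e\le1/4$, because $\Im(-1/G_y)=b_{\bar e}+B_e$. The index $e$ is dropped when it plays no role. With all quantities evaluated at $\eta=0$, set
\begin{equation}\label{e:v}
v(E):=\frac{2(K+1)\,\bbE\,\cT}{\bbE\Im G_o}\quad\text{for }E\in\Sigma\,,\qquad v(E):=0\quad\text{otherwise}.
\end{equation}
Let $D$ be the operator of multiplication by $|x|$. Our first result is a law of large numbers, which involves no averaging over time.

\begin{thm}\label{t:LLN}
Let $\rho$ be any bounded density. For every $\Psi\in\ell^2(\bbT)$ and every bounded Lipschitz function $g:[0,\infty)\to\bbR$,
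\[
\big\|\big(g(D/t)-g(v(H))\big)\,\rme^{-\rmi tH}\Psi\big\|\overset{\bbP}{\longrightarrow}0\qquad\text{as }t\to\infty\,.
\]
\end{thm}

In particular, the law of $|x|/t$ under $|\rme^{-\rmi tH}\Psi(x)|^2$ converges to the law of $v(E)$ under the spectral measure of $\Psi$.

For the critical behaviour we write $\jp x:=\sqrt{1+x^2}$ and assume that
\begin{equation}\label{e:A}
\rho\in C^1(\bbR)\,,\qquad \rho>0\,,\qquad \rho(x)+|\rho'(x)|\le C\jp x^{-2}\,.
\end{equation}
This covers Gaussian and Cauchy potentials. Let $\sfC$ be a standard Cauchy variable. For $\Im\omega\ge0$, we call the law of $\Re\omega+(\Im\omega)\sfC$ the Cauchy$(\omega)$ law. Let $X$ be a variable which, given $\Gamma_e$, is Cauchy$(\Gamma_e)$. With copies $X_j$ of $X$, and all terms independent, put
\[
U:=E+\eta\sfC-V_o+X_2+\dots+X_K\,.
\]
The {\em transfer operator} acts on $L^\infty(\bbR)$ by
\begin{equation}\label{e:Tk}
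T_\kappa h(x):=\bbE\bigg[\Big(\frac{\jp t}{\jp{t+U}}\Big)^{1-2\rmi\kappa}h(t+U)\bigg]\,,\qquad t=-1/x\,.
\end{equation}
At $\kappa=0$ this is a form of the operator in~\cite{AAT}. For small real $\kappa$ it has a simple leading eigenvalue $\lambda(\kappa)>0$ (Lemma~\ref{l:T}). We define
\begin{equation}\label{e:R}
\Lambda:=K\lambda(0)\,,\qquad\sigma^2:=-(\log\lambda)''(0)\,,\qquad
R:=\frac{\pi\sigma}{\sqrt{2\log\Lambda}}\quad\text{if }\Lambda>1\,.
\end{equation}
In the next two statements $\eta=0$, the number $E_0$ is arbitrary, and $\asymp$ means that the ratio lies between two positive constants.

\begin{thm}\label{t:crit}
Assume~\eqref{e:A}. For every admissible $E\in[-E_0,E_0]$ we have $v(E)=0$ if $\Lambda\le1$, and
\[
v(E)\asymp R^3\rme^{-R}\qquad\text{if }\Lambda>1\,.
\]
The constants depend only on $K$, $\rho$ and $E_0$.
\end{thm}

To explain the factor $R^3$, let $\bbP^*$ be the law $\bbP$ biased by $\cT_e$. We shall see that $\bbP^*$ describes a typical edge on the route of the particle, and that $\bbE^*\tau=2/v$. This mean comes from a rare event.

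\begin{prop}\label{p:rare}
Assume~\eqref{e:A}. For every $\epsilon\in(0,1/2)$ there is $\epsilon'>0$ such that the following holds whenever $E\in\Sigma\cap[-E_0,E_0]$ and $R$ is large enough. The event $\cA:=\{\epsilon'\rme^R\le\tau\le\rme^R/\epsilon'\}$ satisfies
\[
\bbE^*(\tau;\,\cA^{\rm c})\le\epsilon\,\bbE^*\tau
\qquad\text{and}\qquad
\bbP^*(\cA)\asymp R^{-3}\,,
\]
with constants that also depend on $\epsilon$.
\end{prop}

Theorem~\ref{t:crit} gives~\eqref{e:pred} wherever $\Lambda$ crosses $1$ linearly and $\sigma$ is smooth. For Cauchy potentials we can verify this.

\begin{cor}\label{c:Lloyd}
Let $K\ge2$ and let $V_o$ have the law of $\gamma\sfC$. There are $E_1,\delta_1>0$ and positive real-analytic functions $\gamma_c$ and $q$ on $(-E_1,E_1)$ with the following property. If $E\in(-E_1,E_1)$ is admissible and $\delta:=\gamma_c(E)-\gamma$ satisfies $|\delta|<\delta_1$, then $v(E)=0$ for $\delta\le0$, and
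\[
v(E)\asymp\delta^{-3/2}\exp\big(-q(E)/\sqrt\delta\,\big)\qquad\text{for }\delta>0\,.
\]
Moreover, $\gamma_c'(E_c)\ne0$ for $0<|E_c|<E_1$. Hence, at disorder $\gamma=\gamma_c(E_c)$, the energy $E_c$ is a mobility edge, and~\eqref{e:pred} holds on its extended side with $\delta=|E-E_c|$.
\end{cor}

We do not identify a limiting constant in front of~\eqref{e:pred}. We also note that compactly supported densities are allowed in Theorem~\ref{t:LLN} but not in the other results.

\subsection{Proof idea and heuristic picture}
The heuristic picture resembles that in the work of Cortines, Hartung and Louidor~\cite{CHL} on branching Brownian motion. They express the mean size of a cluster level set through a spine which is kept below a barrier. Entropic repulsion holds the spine away from the barrier. Nevertheless, the mean comes from the unlikely event that the spine returns to within $O(1)$ of it, at a time of the order of the squared depth of the level set. Its value is therefore the product of a polynomially small return probability and an exceptionally large contribution. Proposition~\ref{p:rare} is modelled on their Proposition~1.1, though we use none of the theorems in~\cite{CHL}.

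Here the spine is a ray in $\bbT$. The weights $\eta|G(o,x)|^2$ describe where a certain non-backtracking walk dies. At the edge $e$ this walk is killed with probability $\eta\tau_e$, and otherwise it chooses the next edge $e'$ with probability proportional to $b_{e'}$. At $\eta=0$ it is stationary and ergodic under $\bbP^*$. Since $2\eta$ is the variable conjugate to time, this leads to $v=2/\bbE^*\tau$ and to Theorem~\ref{t:LLN}.

It remains to estimate $\bbE^*\tau$. Along the spine, \eqref{e:rec} moves $\Gamma$ by random M\"obius maps, as long as one branch dominates the sum of imaginary parts. Thus $\Gamma$ performs a random walk in the hyperbolic plane $\bbH$. Its distance $r$ from $\rmi$ is roughly $|\log b|$. The side branches put a floor under $b$, and this acts as a barrier. The barrier must lie at the radius where confinement exactly offsets the growth rate $\Lambda$ of the number of paths. That is, $\log\Lambda\approx\pi^2\sigma^2/(2r^2)$, or $r\approx R$.

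A walk confined in this way has a stationary radial density proportional to $\sin^2(\pi r/R)$. It therefore spends a fraction $R^{-3}$ of its steps within $O(1)$ of the barrier, where $\tau\approx\rme^R$. These returns dominate the mean, and so $\bbE^*\tau\approx R^{-3}\rme^R$.

To make this rigorous, we compare the mean transmission with an eigenfunction of the walk on $\bbH$. A first moment inequality bounds it from above. A second moment term, which measures the event that two branches contribute together, is concentrated near the barrier. This term gives the lower bounds.

Several other ideas are borrowed. The walk on edges and the proof of its ergodicity are modelled on the harmonic flow of Lyons, Pemantle and Peres~\cite{LPP}. Related flows for the Anderson model appear in~\cite{AW12,AS}. The Cauchy variable $X$ and the mean transmission were used by Miller and Derrida~\cite{MD}, and hyperbolic geometry by Froese, Hasler and Spitzer~\cite{FHS}. The sine profile is familiar from fronts with a cutoff~\cite{BD,BBS}, and it appears in the physics of the present problem~\cite{Z,MF,MG}.

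\subsection*{Remainder of the paper}
Section~\ref{s:2} constructs the spine and the walk on $\bbH$, and gathers the estimates that we need for them. Section~\ref{s:3} proves the main results. The letters $c,C$ denote positive constants whose value is allowed to vary. Under~\eqref{e:A} they depend only on $K$, on $E_0$, on the constant in~\eqref{e:A} and on lower bounds for $\rho$ on compact sets.

\section{A handle on the spine}\label{s:2}
\subsection{Reduction to a killed walk on the edges}
In this subsection $\rho$ is only assumed bounded, and either $\eta>0$, or $\eta=0$ and $E\in\Sigma$. For $e=(x,y)$ define
\[
Qf(e):=\sum_{y'\sim y,\,y'\ne x}\frac{b_{yy'}}{B_e}\,f(y,y')\,,\qquad\text{so that}\quad Q1=1-\eta\tau\,.
\]
We call $f$ {\em covariant} if $f(e)$ is a function of the potential as seen from $e$, in a way that commutes with the automorphisms of $\bbT$.

\begin{lem}\label{l:flow}
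If $f\ge0$ is covariant, then $\bbE[\cT\,Qf]\le\bbE[\cT f]$, with equality when $\eta=0$. If $\eta>0$, then for $k\ge1$,
\begin{gather}
\eta\sum_{|x|\ge k}|G(o,x)|^2=\sum_{e=(o,y)}|G_o|^2\,b_e\,Q^{k-1}1(e)\,,\label{e:surv}\\
\eta^2\,\bbE\sum_x|x|\,|G(o,x)|^2=(K+1)\,\bbE\,\cT\,.\label{e:kubo}
\end{gather}
\end{lem}

\begin{proof}
By~\eqref{e:T}, we have $\cT_{xy}\,b_{yy'}/B_{xy}=|G_y|^2b_{yx}b_{yy'}$. By symmetry, summing this against $f(y,y')$ over $y'$ with $x$ fixed gives the same expectation as summing over $x$ with $y'$ fixed. The second sum equals $|G_y|^2b_{yy'}(B_{y'y}-\eta)f(y,y')$. This is at most $\cT_{yy'}f(y,y')$, with equality if $\eta=0$.

If $e_1,\dots,e_n$ is the path from $o$ to $x$, then $|G(o,x)|=|G_o|\prod_k|\Gamma_{e_k}|$. Together with $\Im(H-z)^{-1}=\eta|H-z|^{-2}$, applied in a subtree, this shows that for $e=(x,y)$ pointing away from $o$,
\begin{equation}\label{e:ward}
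\eta\sum_{x'\text{ beyond }e}|G(o,x')|^2=|G(o,x)|^2\,b_e\,.
\end{equation}
Substituting $|\Gamma_{e_k}|^2=b_{e_k}/B_{e_k}$ gives~\eqref{e:surv}.

Summing~\eqref{e:ward} over all such edges yields $\eta\sum_x|x||G(o,x)|^2$. In the term with a given $x$, apply an automorphism which exchanges $o$ and $x$. The expectation of the sum becomes
\[
\bbE\sum_{y\sim o}b_{oy}\sum_{x\text{ not beyond }(o,y)}|G(o,x)|^2
=\frac1\eta\,\bbE\sum_{y\sim o}b_{oy}|G_o|^2B_{yo}\,,
\]
where we used~\eqref{e:ward} again. This is~\eqref{e:kubo}.
\end{proof}

Let $\mu_o$ be the spectral measure of $\delta_o$. Integrating over $V_y$ in~\eqref{e:rec} gives
\begin{equation}\label{e:weg}
\bbE\big[\Im G_y\,\big|\,(V_x)_{x\ne y}\big]=\int\frac{\Im\omega}{|\omega-s|^2}\,\rho(s)\,\rmd s\le\pi\|\rho\|_\infty\,,
\qquad\omega=z+\sum_{y'\sim y}\Gamma_{yy'}\,.
\end{equation}
In particular $\bbE\mu_o$ is absolutely continuous, so the values of $v$ on a Lebesgue-null set do not affect $v(H)$.

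\begin{lem}\label{l:erg}
Let $E\in\Sigma$. Then $\Im G_o(E+\rmi\eta)\to\Im G_o(E+\rmi0)$ in $L^1(\bbP)$ as $\eta\downarrow0$. At $\eta=0$,
\begin{equation}\label{e:erg}
\bbE[\cT\tau]=\frac{\bbE\Im G_o}{K+1}\,,\qquad
\frac1\ell\sum_{j<\ell}Q^j\tau\ \underset{\ell\to\infty}{\longrightarrow}\ \bbE^*\tau=\frac2{v(E)}\quad\text{in }L^1(\bbP^*)\,.
\end{equation}
Moreover, almost surely the restriction of $\mu_o$ to $\Sigma$ is $\pi^{-1}\Im G_o(E+\rmi0)\,\rmd E$.
\end{lem}

\begin{proof}
The integral in~\eqref{e:weg} is bounded, and it is continuous on $\{\Im\omega>0\}$. Hence the means of $\Im G_o$ converge to the mean of the limit, and Scheff\'e's lemma gives convergence in $L^1$. It follows that on $\Sigma$ the measure $\bbE\mu_o$ has the same density as the mean of the absolutely continuous part of $\mu_o$. This proves the last claim.

The first identity in~\eqref{e:erg} follows by summing $\cT_{xy}\tau_{xy}=|G_y|^2b_{yx}$ over $x$. It gives $\bbE^*\tau=2/v$. Next, $Q$ is a Markov operator on covariant functions of the subtree beyond $e$. By Lemma~\ref{l:flow}, it preserves the law of this subtree under $\bbP^*$, which is equivalent to its law under $\bbP$. All transition probabilities are positive. So if the subtree lies in an invariant set $\mathcal I$, then almost surely so do its $K$ child subtrees. Thus $\bbP(\mathcal I)\le\bbP(\mathcal I)^K$, and the chain is ergodic. The $L^1$ ergodic theorem completes the proof.
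\end{proof}

\subsection{Reduction to a random walk on the hyperbolic plane}
For the rest of this section we assume~\eqref{e:A} and $|E|\le E_0$. Either $0<\eta\le1$, or $\eta=0$ and $E$ is admissible. The letters $x,y$ now denote real numbers. We write $\Gamma=a+\rmi b$ for a copy of $\Gamma_e$, and $\Gamma_i=a_i+\rmi b_i$ for independent copies.

\begin{lem}\label{l:dens}
The density $\varrho$ of $U$ satisfies $\varrho(x)\asymp\jp x^{-2}$ and $|\varrho'(x)|\le C\jp x^{-2}$. Also $\bbP(|\Gamma|\notin[1/M,M])\le C/M$ for $M\ge1$.
\end{lem}

\begin{proof}
Cauchy parameters add under independent sums, and they transform by $\omega\mapsto-1/\omega$ under $x\mapsto-1/x$. Hence, by~\eqref{e:rec}, $-1/X$ has the law of $U+X_1$. The density of the latter is at most $\|\rho\|_\infty$, so that of $X$ is at most $C/x^2$.

Write $U=Y-V_o$. When $Y=s$, one of the $K$ independent terms $E+\eta\sfC,X_2,\dots,X_K$ has modulus at least $|s|/K$. Thus $Y$ has density at most $C/s^2$ for large $|s|$. Since $\varrho(x)=\bbE\rho(Y-x)$, the upper bounds follow from~\eqref{e:A}.

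By tightness and $\rho>0$, the densities of $U$ and $U+X_1$ are bounded below on compact sets. Therefore $X$ has density at least $c/x^2$ for $|x|\ge1$. As $U-X_2$ is tight, $\varrho(x)\ge c/x^2$ for large $|x|$. Finally, a Cauchy$(\omega)$ variable has modulus at least $|\omega|$ with probability at least $1/2$. Apply this with $\omega=\Gamma$ and with $\omega=-1/\Gamma$.
\end{proof}

Let $\bbH$ be the upper half-plane, with hyperbolic distance $d$ and area element $\rmd A=\rmd x\,\rmd y/y^2$. For $\zeta\in\bbH$ put
\[
\zeta':=-1/\zeta\,,\qquad r=r(\zeta):=d(\zeta,\rmi)\,,\qquad
w=w(\zeta):=\frac{\Im\zeta}{1+|\zeta|^2}=\frac1{2\cosh r}\,.
\]
The walk and the pairing that we use are
\[
Pf(\zeta):=\bbE f(\zeta'+U)\,,\qquad (f_1,f_2):=\int f_1(\zeta)\,f_2(1/\bar\zeta)\,\rmd A(\zeta)\,.
\]
The maps $\zeta\mapsto\zeta'$ and $\zeta\mapsto1/\bar\zeta$ are involutions which preserve $r$ and area. With $\zeta'=x+\rmi y$ we have $(Pf_1,f_2)=\bbE\int f_1(x+U+\rmi y)f_2(-x+\rmi y)\,\rmd A$. The substitution $x\mapsto-x-U$ then gives
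\begin{equation}\label{e:sym}
(Pf_1,f_2)=(f_1,Pf_2)\qquad\text{for }f_1,f_2\ge0\,.
\end{equation}

\subsection{Estimates for the walk}
Let $\fm(\rmd x):=\rmd x/(\pi\jp x^2)$ be the uniform measure on the circle $\bbR\cup\{\infty\}$. By Lemma~\ref{l:dens}, uniformly in $t$,
\begin{equation}\label{e:mom}
\bbE\big(\jp t/\jp{t+U}\big)^\alpha\le C\qquad\text{for }0\le\alpha\le2\,.
\end{equation}

\begin{lem}\label{l:T}
There is a constant $\kappa_1>0$ such that, for $\kappa\in[-\kappa_1,\kappa_1]$, the operator $T_\kappa$ has a simple leading eigenvalue $\lambda(\kappa)$, with eigenfunction $h_\kappa=h_0+O(\kappa)$ in $L^\infty$. The function $\lambda$ is real, even, analytic and decreasing on $[0,\kappa_1]$, and
\begin{equation}\label{e:exp}
\log\lambda(\kappa)=\log\lambda(0)-\sigma^2\kappa^2/2+O(\kappa^4)\,.
\end{equation}
We have $\lambda(0)\asymp1$, $\sigma\asymp1$ and $h_0\asymp1$, and $h_0$ is uniformly H\"older continuous on the circle. For admissible $E$, $\Lambda(E+\rmi\eta)\to\Lambda(E)$ as $\eta\downarrow0$.
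\end{lem}

\begin{proof}
With respect to $\fm$, the kernel of $T_\kappa$ is
\[
k_\kappa(x,s)=\pi\varrho(s-t)\jp t^{1-2\rmi\kappa}\jp s^{1+2\rmi\kappa}\,,\qquad t=-1/x\,.
\]
So $k_0(x,s)\asymp\jp t\jp s\jp{s-t}^{-2}$. The integral of this over $|s|\ge1$ is $\asymp1$: use~\eqref{e:mom} for the upper bound, and points $s$ within distance $2$ of $t$ for the lower bound.

To compute the kernel of $T_0^2$, split the intermediate point according to whether its modulus exceeds $1$. The two parts are $\asymp\jp s^{-1}$ and $\asymp\jp t^{-1}$, respectively. Consequently the kernel of $T_0^4$ is $\asymp1$. By Birkhoff's theorem~\cite{Bir}, an operator with such a kernel has a positive eigenfunction $h_0\asymp1$, unique up to scale. By uniqueness, $h_0$ is also an eigenfunction of $T_0$.

The Markov operator $(\lambda(0)h_0)^{-1}T_0(h_0\,\cdot)$ satisfies Doeblin's condition in four steps, so $T_0$ has a uniform spectral gap. By~\eqref{e:mom}, $T_\kappa$ is analytic and uniformly bounded on $|\Im\kappa|<1/2$. Analytic perturbation theory~\cite[Ch.~VII]{Kato} now provides $\lambda(\kappa)$ and $h_\kappa$, analytic and bounded on a fixed disc. We normalize by $\int h_\kappa\,\rmd\fm=1$.

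The identity $k_\kappa(x,s)=k_{-\kappa}(1/s,1/x)$ gives $\lambda(\kappa)=\lambda(-\kappa)$. For real $\kappa$, complex conjugation gives $\lambda(-\kappa)=\overline{\lambda(\kappa)}$. This proves~\eqref{e:exp}.

Let $(x_0,x_1)$ be one stationary step of the Markov operator above. Write $h_\kappa/h_0=1+\rmi\kappa h^\circ+O(\kappa^2)$, where $h^\circ$ is real and $|h^\circ|\le C$. Expanding the eigenvalue equation to second order gives
\[
\sigma^2=\bbE\big(2\log(\jp{x_1}/\jp{1/x_0})+h^\circ(x_1)-h^\circ(x_0)\big)^2\,.
\]
For every fixed $M$, the event $\{1\le|x_0|\le2,\ |x_1|\ge M\}$ has probability bounded below. Hence $\sigma\ge c$, and $\lambda$ is decreasing on $[0,\kappa_1]$ once $\kappa_1$ is small.

For the regularity, let
\[
\hat h(t):=\lambda(0)h_0(-1/t)=\jp t\int\varrho(s-t)\jp s^{-1}h_0(s)\,\rmd s\,.
\]
The bound on $\varrho'$ gives $|\hat h'|\le C$. So $h_0$ is Lipschitz on the circle away from $0$, and $|h_0(x)-h_0(\tilde x)|\le C|x-\tilde x|/|x\tilde x|$. In particular $h_0(s)=h_0(\infty)+O(1/\jp s)$. For large $|t|$, split the expectation in~\eqref{e:Tk} at $|U|=|t|^{1/2}$, and use Cauchy--Schwarz and~\eqref{e:mom} on the tail. This gives $\hat h(t)=h_0(\infty)+O(|t|^{-1/4})$, that is, $|h_0(x)-h_0(0)|\le C|x|^{1/4}$. Use the first bound when $|x|\ge|x-\tilde x|^{1/3}$ and the second otherwise. It follows that $h_0$ is H\"older with exponent $1/12$.

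Finally, as $\eta\downarrow0$, $\varrho$ converges pointwise and hence in $L^1$. By Cauchy--Schwarz and~\eqref{e:mom}, $T_0$ converges in norm, and so $\Lambda$ converges.
\end{proof}

The next lemma provides the sine profile. The linear vanishing of $f_\kappa$ at radius $L$ is what expresses the entropic repulsion.

\begin{lem}\label{l:f}
After decreasing $\kappa_1$, there are a constant $A_0\ge1$ and continuous real functions $f_\kappa$ on $\bbH$, $0\le\kappa\le\kappa_1$, such that $Pf_\kappa=\lambda(\kappa)f_\kappa$ and $f_0\asymp(1+r)\rme^{-r/2}$. For $\kappa>0$ and $L:=\pi/\kappa$,
\begin{enumerate}
\item[(i)] $f_\kappa\asymp\rme^{-r/2}\big(1+\min(r,L-r)\big)$ for $r\le L-A_0$;
\item[(ii)] $f_\kappa<0$ for $L+A_0\le r\le3L/2$;
\item[(iii)] $|f_\kappa|\le C\rme^{-r/2}\big(1+\min(r,|L-r|)\big)$ everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Pi(\zeta,x):=\jp x^2\Im\zeta/|\zeta-x|^2$ be the Poisson kernel, and set
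\[
f_\kappa(\zeta):=\Re\int h_\kappa(x)\,\Pi(\zeta,x)^{1/2+\rmi\kappa}\,\fm(\rmd x)\,.
\]
We have $\Pi(\zeta'+U,t+U)=\Pi(\zeta',t)\jp{t+U}^2/\jp t^2$ and $\Pi(\zeta',-1/x)=\Pi(\zeta,x)$. Changing variables shows that applying $P$ to the integral replaces $h_\kappa$ by $T_\kappa h_\kappa$. As $\lambda(\kappa)$ is real, $Pf_\kappa=\lambda(\kappa)f_\kappa$.

Let $\xi$ be the boundary point in the direction of $\zeta$, seen from $\rmi$, and let $\vartheta$ be the angle between $\xi$ and $x$. Then $\Pi=(\cosh r-\sinh r\cos\vartheta)^{-1}$, so $\Pi^{1/2}\le C\rme^{-r/2}/|\vartheta|$ for $r\ge1$. Mehler's formula for the Legendre function gives, for $r\ge1$,
\[
\int\Pi^{1/2+\rmi\kappa}\rmd\fm=\frac2\pi\int_0^r\frac{\cos(\kappa s)\,\rmd s}{\sqrt{2\cosh r-2\cosh s}}
=\frac2\pi\,\rme^{-r/2}\Big(\frac{\sin\kappa r}\kappa+O(1)\Big)\,.
\]
The last step uses $2\cosh r-2\cosh s=\rme^r(1-\rme^{s-r})(1-\rme^{-s-r})$.

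Replacing $h_\kappa$ by $h_0$ in the definition of $f_\kappa$ costs $O(\kappa r\rme^{-r/2})$. By H\"older continuity, replacing $h_0$ by $h_0(\xi)$ costs $O(\rme^{-r/2})$. Therefore
\[
f_\kappa(\zeta)=\rme^{-r/2}\Big(\frac2\pi\,h_0(\xi)\,\frac{\sin\kappa r}\kappa+O(1+\kappa r)\Big)\,,\qquad r\ge1\,.
\]
On a fixed ball, $f_\kappa=f_0+O(\kappa)\asymp1$ for small $\kappa$. All the claims follow.
\end{proof}

\subsection{Moment bounds for the transmission}
Assume now in addition that $\eta>0$ or $E\in\Sigma$, so that $b>0$. With $j(s):=s/(1+s)$, define
\[
u(\zeta):=\bbE\,\frac{b\,\Im\zeta}{|\zeta+\Gamma|^2}\,,\qquad
\psi(y):=\bbE\Big[\frac{yb}{y+b}\cdot\frac{1+b}{a^2+(1+b)^2}\Big]\,,\qquad
J(y):=\bbE\,j(b/y)\,.
\]
The function $u$ is continuous, and $\bbE\,\cT=\bbE\,u(-1/\Gamma)$. The function $\psi$ is positive, increasing and concave. Thus
\begin{equation}\label{e:conc}
\psi(sy)\le\max(1,s)\,\psi(y)\,,\qquad c\min(y,\eta)\le\psi(y)\le yJ(y)\le y\,.
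\end{equation}
The lower bound here uses $b\ge\eta|\Gamma|^2$ and Lemma~\ref{l:dens}. The same lemma gives $J(y)\le C/M+CM^2\psi(y)/y$ for $M\ge1$. Optimizing over $M$,
\begin{equation}\label{e:J}
J(y)\le C\big(\psi(y)/y\big)^{1/3}\,.
\end{equation}

The next lemma compares $u$ with its first moment approximation $KPu$. The difference $N:=KPu-u$ is bounded by a second moment.

\begin{lem}\label{l:u}
Write $\zeta'=x+\rmi y$. Then
\begin{gather}
Pu\le u\le KPu+C\eta\,,\label{e:first}\\
N(\zeta)\le K^2J(y)\,\sup_{s\in\bbR}u(s+\rmi y)\,,\label{e:second}\\
c\,\psi(w)\le u(\zeta)\le C\big(\psi(w)+\eta\big)\,.\label{e:rad}
\end{gather}
\end{lem}

\begin{proof}
The expression $b\Im\zeta/|\zeta+\Gamma|^2$ is unchanged if $\zeta$ and $\Gamma$ are replaced by $-1/\zeta$ and $-1/\Gamma$. Put
\[
Z:=\zeta'+z-V_o+\sum_{i=1}^K\Gamma_i\,,\qquad B:=\eta+\sum_{i=1}^Kb_i\,,
\]
so that $\Im Z=y+B$. Given $V_o$ and $\Gamma_2,\dots,\Gamma_K$, we may take $U$ to be Cauchy$(z-V_o+\sum_{i\ge2}\Gamma_i)$. Averaging over $U$ evaluates a bounded harmonic function at this parameter. Using this together with~\eqref{e:rec},
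\begin{equation}\label{e:uPu}
u(\zeta)=\bbE\Big[\frac{y\Im Z}{|Z|^2}\,j(B/y)\Big]\,,\qquad
Pu(\zeta)=\bbE\Big[\frac{y\Im Z}{|Z|^2}\,j(b_1/y)\Big]\,.
\end{equation}
The function $j$ is increasing and subadditive, and $y\,j(\eta/y)\le\eta$. Also $\bbE[\Im Z/|Z|^2]\le\pi\|\rho\|_\infty$. This gives~\eqref{e:first}.

Next we use the inequality $\sum_ij(s_i)-j(\sum_is_i)\le\sum_{i\ne k}j(s_i)j(s_k)$. In the term $(i,k)=(1,2)$, condition on everything except $\Gamma_1$. The conditional mean of $y\,j(b_1/y)\Im Z/|Z|^2$ is an average of $u$ over the line at height $y$. This proves~\eqref{e:second}.

For~\eqref{e:rad}, convolving two Cauchy densities shows that $\int u(s+\rmi y)\jp s^{-2}\rmd s\asymp\psi(y)$ for $y\le1$. Suppose first that $|\zeta|\ge1$. Then $|\zeta'|\le1$ and $y\asymp w$, so $Pu(\zeta)\asymp\psi(w)$ by Lemma~\ref{l:dens}. Now~\eqref{e:rad} follows from~\eqref{e:first}.

Suppose next that $|\zeta|<1$. With probability at least $c$ we have $|U|\le1$ and $Ux\ge0$. On this event $|\zeta'+U|\ge1$ and $w(\zeta'+U)\asymp w$. Thus $u\ge Pu\ge c\,\psi(w)$.

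For the upper bound, Lemma~\ref{l:dens} gives $\bbE\,w(\zeta'+U)\le Cw$. By the first case and Jensen's inequality, the event $|\zeta'+U|\ge1$ contributes at most $C(\psi(w)+\eta)$ to $Pu(\zeta)$. The complementary event requires $y<1$, and it contributes at most
\[
C\jp x^{-2}\int_{-1}^1u(s+\rmi y)\,\rmd s\le C\jp x^{-2}\psi(y)\le C\psi(w)\,,
\]
by~\eqref{e:conc}. We conclude using~\eqref{e:first}.
\end{proof}

\section{Proof of Main Results}\label{s:3}
\subsection{Proof of Theorem~\ref{t:LLN}}
In this subsection $x,y$ are vertices again. The main step is to show that the level at which the killed walk dies is asymptotically exponential.

\begin{lem}\label{l:death}
Let $E\in\Sigma$ and $\beta:=2/v(E)$. For every $s\ge0$, as $\eta\downarrow0$,
\[
\eta\sum_{|x|\ge s/\eta}|G(o,x)|^2\longrightarrow\rme^{-\beta s}\,\Im G_o(E+\rmi0)\qquad\text{in }L^1(\bbP)\,.
\]
\end{lem}

We deduce the theorem first.

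\begin{proof}[Proof of Theorem~\ref{t:LLN}]
We may assume that $g(0)=0$. For a bounded real Borel function $\chi$ and $T>0$, let
\[
F_T(s):=\big\langle\chi(H)\rme^{-\rmi sTH}\delta_o,\ g(D/T)\,\rme^{-\rmi sTH}\delta_o\big\rangle\,,\qquad
F(s):=\int\chi(E)\,g(sv(E))\,\mu_o(\rmd E)\,.
\]
We claim that $F_T(1)\to F(1)$ in probability. Changing $\chi$ changes both sides by at most $\|g\|_\infty$ times the $L^2(\mu_o)$ norm of the change. Approximating in $L^2(\bbE\mu_o)$, we may therefore take $\chi$ continuous with compact support.

Fix $\alpha>0$ and put $\eta=\alpha/(2T)$. By Plancherel's theorem,
\[
\alpha\int_0^\infty\rme^{-\alpha s}F_T(s)\,\rmd s
=\frac\eta\pi\int\big\langle\chi(H)(H-z)^{-1}\delta_o,\ g(D/T)(H-z)^{-1}\delta_o\big\rangle\,\rmd E\,.
\]
By Cauchy--Schwarz, replacing $\chi(H)$ by $\chi(E)$ causes an error of at most
\[
\|g\|_\infty\,\sup_E\big(\bbE|\chi(E+\eta\sfC)-\chi(E)|^2\big)^{1/2}\,,
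\]
which tends to $0$. We are left with
\[
\frac1\pi\int\chi(E)\,I_\eta(E)\,\rmd E\,,\qquad I_\eta(E):=\eta\sum_xg(2\eta|x|/\alpha)\,|G(o,x)|^2\,.
\]
For $E\in\Sigma$, Lemma~\ref{l:death} gives
\[
I_\eta(E)\longrightarrow\Im G_o(E+\rmi0)\,\alpha\int_0^\infty\rme^{-\alpha s}g(sv(E))\,\rmd s\qquad\text{in }L^1(\bbP)\,.
\]
For admissible $E\notin\Sigma$, \eqref{e:T} shows that $\cT\to0$ almost surely and boundedly. Then $\bbE|I_\eta(E)|\to0$ by~\eqref{e:kubo}, since $g$ is Lipschitz and $g(0)=0$. Moreover $\bbE|I_\eta(E)|\le\pi\|\rho\|_\infty\|g\|_\infty$ for all $E$. By dominated convergence and the last claim of Lemma~\ref{l:erg}, the Laplace transform of $F_T$ at $\alpha$ converges in probability to that of $F$.

The potential commutes with $g(D/T)$. Hence $\|[H,g(D/T)]\|\le(K+1){\rm Lip}(g)/T$, and the functions $F_T$ are uniformly bounded and uniformly Lipschitz. Every sequence $T\to\infty$ has a subsequence along which the Laplace transforms converge almost surely at all rational $\alpha>0$. By Arzel\`a--Ascoli and the uniqueness of Laplace transforms, $F_T\to F$ pointwise along this subsequence. This proves the claim.

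Now expand the square of the norm in the theorem for $\Psi=\delta_o$. Applying the claim to the pairs $(1,g^2)$ and $(g\circ v,g)$ in place of $(\chi,g)$ shows that it tends to $0$. The same holds for every $\delta_x$ by homogeneity, since moving the origin to $x$ changes $g(D/t)$ by $O(|x|/t)$ in norm. Linearity and density give the result for all $\Psi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:death}]
The case $s=0$ is part of Lemma~\ref{l:erg}. For $s>0$, fix $M$ and $\ell$. For $e=(o,y)$, let $\pi_e:=|G_o|^2b_e1_{\{B_{\bar e}\ge1/M\}}$, and note that $\pi_e\le M\cT_e$. Set
\[
p_k:=\sum_{e=(o,y)}\pi_e\,Q^{k-1}1(e)\,,\qquad
\Delta_\ell:=\Big|\frac1\ell\sum_{j<\ell}Q^j\tau-\beta\Big|\,.
\]
Since $1-Q^\ell1=\eta\sum_{j<\ell}Q^j\tau$, Lemma~\ref{l:flow} gives
\[
\bbE\big|p_{k+\ell}-(1-\eta\ell\beta)p_k\big|\le\eta\ell\,\bbE\sum_e\pi_eQ^{k-1}\Delta_\ell(e)\le\eta\ell\,M(K+1)\,\bbE[\cT\Delta_\ell]\,.
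\]
Iterating, for $\eta\ell\beta\le1$ and $n\ge1$,
\begin{equation}\label{e:gron}
\bbE\big|p_{1+n\ell}-(1-\eta\ell\beta)^np_1\big|\le n\eta\ell\,M(K+1)\,\bbE[\cT\Delta_\ell]\,.
\end{equation}

Let $\eta\downarrow0$ with $\ell$ fixed. Each $\cT Q^j\tau$ converges almost surely. Its mean is at most $\bbE[\cT\tau]$. Since $\cT_{xy}\tau_{xy}\le\Im G_y$ is uniformly integrable, $\bbE[\cT\tau]$ converges to its value at $\eta=0$. By the equality case of Lemma~\ref{l:flow}, that value is the mean of the limit of $\cT Q^j\tau$. So $\cT Q^j\tau$ converges in $L^1$, by the lemmas of Fatou and Scheff\'e. Hence $\bbE[\cT\Delta_\ell]$ converges to its value at $\eta=0$, and by~\eqref{e:erg} this value vanishes as $\ell\to\infty$.

By~\eqref{e:surv}, $p_k$ differs from $\eta\sum_{|x|\ge k}|G(o,x)|^2$ by at most $\Im G_o\,1_{\{\min_eB_{\bar e}<1/M\}}$. By uniform integrability, the mean of this error vanishes when $\eta\downarrow0$ and then $M\to\infty$. For $k=1$, the sum equals $\Im G_o-\eta|G_o|^2$, which tends to $\Im G_o(E+\rmi0)$ in $L^1$. Now apply~\eqref{e:gron} to the two integers $n$ for which $1+n\ell$ is adjacent to $s/\eta$, and use the monotonicity of $p_k$. Letting $\eta\downarrow0$, then $\ell\to\infty$, and then $M\to\infty$ finishes the proof.
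\end{proof}

\subsection{Proofs of Theorem~\ref{t:crit} and Proposition~\ref{p:rare}}
We return to the setting of Lemma~\ref{l:u}. Let $\kappa_0\in(0,\kappa_1]$ be a small constant, which is fixed in the proof of Lemma~\ref{l:bar}. When $\Lambda>1$, let $\kappa$ be the largest number in $(0,\kappa_0]$ with $K\lambda(\kappa)\ge1$, and put $L:=\pi/\kappa$. Then either $\kappa=\kappa_0$ or $K\lambda(\kappa)=1$. In both cases, \eqref{e:exp} gives
\begin{equation}\label{e:LR}
L=R+O(1)\,,\qquad L\asymp R\,,\qquad \Lambda-1\asymp L^{-2}\,.
\end{equation}
We use three lemmas. The first bounds the profile, the second shows that the barrier is reached, and the third gives the total mass.

\begin{lem}\label{l:up}
If $\Lambda>1$, then for $0\le r\le L$,
\[
\psi(\rme^{-r})\le C\big(\psi(\rme^{-L})+\eta\big)\,\rme^{(L-r)/2}\big(1+\min(r,L-r)\big)\,.
\]
\end{lem}

\begin{lem}\label{l:bar}
If $\Lambda>1$ and $\eta\le\rme^{-L}$, then $\psi(\rme^{-L})\ge c\,\rme^{-L}$.
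\end{lem}

\begin{lem}\label{l:mass}
If $\eta=0$ and $E\in\Sigma$, then $\Lambda>1$ and $\bbE\,\cT\asymp L^3\rme^{-L}$.
\end{lem}

We record two consequences, valid when $\Lambda>1$ and $\eta\le\rme^{-L}$. Let $p:=5/9$ and $\theta:=\rme^L\psi(\rme^{-L})\in(0,1]$. By~\eqref{e:conc}, $\eta\le C\theta\rme^{-L}$. So Lemma~\ref{l:up} and~\eqref{e:J} give, for $c\le t\le\rme^L$,
\begin{equation}\label{e:pow}
\psi(t\rme^{-L})+\eta\le C\theta\rme^{-L}t^p\,,\qquad J(t\rme^{-L})\le C\theta^{1/3}t^{-4/27}\,.
\end{equation}
Also, Lemma~\ref{l:bar} and~\eqref{e:conc} give $J(\rme^{-L})\ge c$. Hence, for some constant $c_1>0$,
\begin{equation}\label{e:floor}
\bbP(b\ge c_1\rme^{-L})\ge c_1\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
If $\Lambda(E)\le1$, then $E\notin\Sigma$ by Lemma~\ref{l:mass}, and $v(E)=0$. Suppose that $\Lambda(E)>1$. By Lemma~\ref{l:T} and~\eqref{e:LR}, $L$ stays bounded as $\eta\downarrow0$. So~\eqref{e:floor} holds for all small $\eta$, and its limit shows that $E\in\Sigma$. By~\eqref{e:weg}, Lemma~\ref{l:dens} and $\rho>0$, we have $\bbE\Im G_o\asymp1$. The theorem now follows from~\eqref{e:v}, Lemma~\ref{l:mass} and~\eqref{e:LR}.
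\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rare}]
We first show that $\bbP(\cA^{\rm c})$ is small when $\epsilon'$ is small and $R$ is large. Recall that $1/\tau=B=\sum_ib_i$. For $K\le t\le\rme^L$, \eqref{e:pow} gives
\[
\bbP(B>t\rme^{-L})\le2KJ(t\rme^{-L}/K)\le Ct^{-4/27}\,.
\]
For the other tail, $b\ge|\Gamma|^2\max(b_1,b_2)$ and Lemma~\ref{l:dens} give
\[
\bbP(b<y/M^2)\le\bbP(b<y)^2+C/M\,.
\]
Start from~\eqref{e:floor}, take $M$ large, and iterate a fixed number of times. This makes $\bbP(b<\epsilon'\rme^{-R})$, and with it $\bbP(B<\epsilon'\rme^{-R})$, as small as we like.

For an edge $e$ ending at a vertex $y$, the event $\cA$ does not depend on $V_y$, and $\cT_e\tau_e\le\Im G_y$. By~\eqref{e:weg}, $\bbE[\cT\tau;\cA^{\rm c}]\le\pi\|\rho\|_\infty\bbP(\cA^{\rm c})$. On the other hand, $\bbE[\cT\tau]\asymp1$ by~\eqref{e:erg}. This proves the first claim. Since $\tau\asymp\rme^R$ on $\cA$, it follows that $\bbP^*(\cA)\asymp\rme^{-R}\,\bbE^*\tau=2\rme^{-R}/v\asymp R^{-3}$.
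\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:up}]
For bounded $L$ the claim follows from~\eqref{e:conc}. So assume that $L$ is large and $K\lambda(\kappa)=1$. Put $S:=\psi(\rme^{-L})+\eta$ and $F:=\rme^{L/2}f_\kappa$. By Lemma~\ref{l:f}, $KPF=F$, and $F\ge-C_1$ on $\bbH$ for some constant $C_1>0$. Let $C_2:=4KC_1$. By part~(i) of that lemma, we can fix $A_1\ge A_0$ such that $F\ge2C_2$ on the ball $\cB:=\{r\le L-A_1\}$.

We have $r(\zeta'+U)\le r(\zeta)+r(\rmi+U)$. Hence there is a constant $A_2$ such that $P1_\cB\ge3/4$ on $\cB_0:=\{r\le L-A_1-A_2\}$. The function $\widetilde F:=(F-C_2)1_\cB$ is at least $C_2$ on $\cB$. On $\cB_0$ it satisfies
\[
KP\widetilde F\le F+KC_1-\tfrac32C_2=\widetilde F-\tfrac14C_2\,.
\]

Let $M:=\max_\cB u/\widetilde F$. By~\eqref{e:rad} and~\eqref{e:conc}, $u\le CS$ outside $\cB_0$. So if the maximum is attained outside $\cB_0$, then $M\le CS$. If it is attained in $\cB_0$, then at that point~\eqref{e:first} gives
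\[
M\widetilde F=u\le CS+MKP\widetilde F\le CS+M\widetilde F-\tfrac14C_2M\,,
\]
and again $M\le CS$. Thus $u\le CSF$ on $\cB$. The claim follows from~\eqref{e:rad} and Lemma~\ref{l:f}(i) when $r\le L-A_1$, and from~\eqref{e:conc} for the remaining $r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:bar}]
Let $\varphi:=\max(f_\kappa,0)\,1_{\{r\le3L/2\}}$. By Lemma~\ref{l:f}(ii), it is supported in $\{r\le L+A_0\}$. By~\eqref{e:sym},
\begin{equation}\label{e:dual}
(u,KP\varphi-\varphi)=(N,\varphi)\,.
\end{equation}
We show that the left side is at least of order $\theta\rme^{-L/2}$, while the right side is at most of order $\theta^{4/3}\rme^{-L/2}$.

{\em The left side.} The constants in this step do not depend on $\kappa_0$. By Lemma~\ref{l:f}(iii), $f_\kappa\le\varphi+CL\rme^{-3L/4}$ everywhere. As $K\lambda(\kappa)\ge1$, this gives $KP\varphi-\varphi\ge-CL\rme^{-3L/4}$ on $\{\varphi>0\}$. On that set, $u\le C\theta w$ by~\eqref{e:rad} and~\eqref{e:conc}. The integral of $w$ over $\{r\le L+A_0\}$ is at most $CL$. Hence $\{\varphi>0\}$ contributes at least $-C\theta L^2\rme^{-3L/4}$.

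On $\{\varphi=0\}$ the integrand is non-negative. With $y_0:=\rme^{A_0+3-L}$ and $M:=3\rme^{A_0+2}$, consider
\[
\cS:=\big\{\zeta:\ \zeta'=x+\rmi y,\ \ M\le x\le2M,\ \ y_0\le y\le2y_0\big\}\,.
\]
This set has area $\asymp\rme^L$, and $L+A_0<r\le L+C$ on it. So $\varphi=0$ and $\psi(w)\ge c\theta\rme^{-L}$ on $\cS$. From any point of $\cS$, the event $|x+U|\le1$ has probability at least $c$. On this event $L-C\le r(\zeta'+U)\le L-A_0$. By Lemma~\ref{l:f}(i), $P\varphi\ge c\rme^{-L/2}$ on $\cS$. Therefore
\[
(u,KP\varphi-\varphi)\ge c\,\theta\rme^{-L/2}-C\theta L^2\rme^{-3L/4}\ge\tfrac c2\,\theta\rme^{-L/2}\,,
\]
provided that $L\ge\pi/\kappa_0$ is large enough. This fixes $\kappa_0$.

{\em The right side.} By~\eqref{e:second},
\[
(N,\varphi)\le K^2\int_0^\infty J(y)\,\sup_su(s+\rmi y)\,\Big(\int\varphi(x+\rmi y)\,\rmd x\Big)\,\frac{\rmd y}{y^2}\,.
\]
Lemma~\ref{l:f}(iii) gives $\varphi\le C\rme^{-L/2}(w\rme^L)^p$. Since $p>1/2$, the inner integral is at most $C\rme^{-L/2}(y\rme^L)^p\jp y^{1-2p}$. It vanishes unless $y\ge c\rme^{-L}$.

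For $y=t\rme^{-L}\le1$, we bound the other two factors by~\eqref{e:rad} and~\eqref{e:pow}. This range contributes at most
\[
C\theta^{4/3}\rme^{-L/2}\int_c^\infty t^{\,2p-\frac4{27}-2}\,\rmd t\,,
\]
and the integral converges because the exponent is $-28/27$. For $y\ge1$ we use $J(y)\le J(1)$ and $u\le C(\psi(1)+\eta)$, together with~\eqref{e:pow} at $t=\rme^L$. This range contributes at most
\[
C\theta^{4/3}\rme^{-L/2}\,\rme^{-L/27}\int_1^\infty y^{-1-p}\,\rmd y\,.
\]
Thus~\eqref{e:dual} yields $\theta\le C\theta^{4/3}$. Since $\theta>0$, we obtain $\theta\ge c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:mass}]
Since $u\le Cw$, the pairing $(u,f_0)$ is finite. So~\eqref{e:sym} gives
\begin{equation}\label{e:bal}
(\Lambda-1)\,(u,f_0)=(N,f_0)\,.
\end{equation}
Write $\zeta'=x+\rmi y$. By~\eqref{e:uPu} with $\eta=0$ and the subadditivity of $j$,
\begin{equation}\label{e:Nlow}
N(\zeta)\ge\bbE\Big[\frac{y\Im Z}{|Z|^2}\Big(j\big(\tfrac{b_1}y\big)+j\big(\tfrac{b_2}y\big)-j\big(\tfrac{b_1+b_2}y\big)\Big)\Big]>0\,.
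\end{equation}
It follows that $\Lambda>1$.

Next we express $\bbE\,\cT$ through $\psi$. Let $W:=w(\Gamma)\le1/2$. We have
\[
\frac{b\,\Im\zeta}{|\zeta+\Gamma|^2}=\frac1{2+2\cosh d(\zeta,-\bar\Gamma)}\,.
\]
By the hyperbolic law of cosines, the average of this over a circle centred at $\rmi$ equals $wW/(w+W)$. Averaging~\eqref{e:rad} over circles therefore shows that $\psi(y)\asymp\bbE\min(y,W)$ for $y\le1$. With $W'$ an independent copy of $W$,
\[
\bbE\,\cT=\bbE\,u(-1/\Gamma)\asymp\bbE\min(W,W')=\int_0^1\bbP(W>y)^2\,\rmd y\asymp\int_0^1\Big(\frac{\psi(y)}y\Big)^2\rmd y\,.
\]
In the last step we used $\psi(y)/y\asymp y^{-1}\int_0^y\bbP(W>s)\,\rmd s$. One inequality then follows from monotonicity, and the other is Hardy's inequality. In terms of $\phi(r):=\rme^{(L+r)/2}\psi(\rme^{-r})$, this reads
\[
\bbE\,\cT\asymp\rme^{-L}\int_0^\infty\phi(r)^2\,\rmd r\,.
\]
By Lemma~\ref{l:up}, $\phi\le CL$ on $[0,L]$. By~\eqref{e:conc}, $\phi(r)\le\rme^{(L-r)/2}$ for all $r$. This proves the upper bound.

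For the lower bound, Lemma~\ref{l:bar} gives $\phi\ge c$ on $[L,L+1]$, which suffices when $L$ is bounded. Let $L$ be large, and consider those $\zeta$ with $|x|\le1$ and $\rme^{-L}\le y\le2\rme^{-L}$. By~\eqref{e:floor} and Lemma~\ref{l:dens}, with probability at least $c$ we have $b_1,b_2\ge c_1\rme^{-L}$ and $|\Gamma_i|\le C$ for all $i$. On this event the bracket in~\eqref{e:Nlow} is at least $c$, because it is increasing in $b_1$ and $b_2$. The mean of $\Im Z/|Z|^2$ over $V_o$ is also at least $c$, because $\rho>0$. Hence $N\ge c\rme^{-L}$ on a set of area $\asymp\rme^L$ on which $r=L+O(1)$. This gives $(N,f_0)\ge cL\rme^{-L/2}$.

By~\eqref{e:bal} and~\eqref{e:LR}, we get $(u,f_0)\ge cL^3\rme^{-L/2}$. In polar coordinates, using~\eqref{e:rad}, this says that
\[
\int_0^\infty(1+r)\,\phi(r)\,\rmd r\ge cL^3\,.
\]
The range $r\ge L$ contributes only $O(L)$. The Cauchy--Schwarz inequality on $[0,L]$ now gives $\int_0^L\phi^2\ge cL^6/L^3=cL^3$, as required.
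\end{proof}

\subsection{Proof of Corollary~\ref{c:Lloyd}}
\begin{proof}
We first identify $U$, following Lloyd~\cite{Ll}. Let $g\in\bbH$ solve $g=-1/(z+\rmi\gamma+Kg)$. On a tree truncated at depth $n$, induction on~\eqref{e:rec} shows that $X$ is Cauchy$(g_n)$, where $g_{n+1}=-1/(z+\rmi\gamma+Kg_n)$. Let $n\to\infty$ and then $\eta\downarrow0$. We find that, at admissible energies, $U$ is Cauchy$(\omega)$ with
\[
\omega=E+\rmi\gamma+(K-1)g\,,\qquad\omega+g=-1/g\,.
\]
The density $\varrho$ is real-analytic in $(E,\gamma)$ for the norm $\sup_x\jp x^2|\varrho(x)|$. The operator $T_\kappa$ is linear and bounded in $\varrho$ for this norm. Thus $\Lambda$ and $\sigma$ are real-analytic functions on $\bbR\times(0,\infty)$.

Conjugating by $\jp x^{-1}$ turns $T_0$ into $\widetilde Th(x)=|x|^{-1}\bbE h(U-1/x)$. We test it on $h(x)=|x+g|^{-1}$. For real $t$, put $d_t:=|t+\omega+g|$. Then
\[
d_t^{-1}\le\bbE|t+U+g|^{-1}\le C\log(2+\Im\omega/\Im g)\,d_t^{-1}\,,
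\]
with an absolute constant $C$. The first inequality holds because $\bbE(t+U+g)^{-1}=(t+\omega+g)^{-1}$. For the second, split at $|t+U+g|=d_t/4$. Below this threshold the density of $U$ is at most $C\Im\omega/d_t^2$, and we use $\Im\omega\le d_t$.

At $t=-1/x$ we have $|x|^{-1}d_t^{-1}=|g|\,h(x)$. Since $\Im\omega/\Im g=|g|^{-2}-1$, we conclude that
\begin{equation}\label{e:Lb}
K|g|\le\Lambda\le CK|g|\log(2+|g|^{-2})\,.
\end{equation}
Now $|g|^2<1/K$, and so $g\to0$ as $|E|+\gamma\to\infty$. Hence $\Lambda\to0$ in this limit. At $E=0$ we have $|g|(\gamma+K|g|)=1$, so $K|g|\to\sqrt K$ as $\gamma\downarrow0$. Therefore $\Lambda(0,\gamma_*)=1$ for some $\gamma_*>0$.

Next we show that $\partial_\gamma\Lambda(0,\gamma)<0$. At $E=0$ we have $\omega=\rmi\alpha$ with $\alpha=|g|^{-1}-|g|$, and $\rmd\alpha/\rmd\gamma>0$. On $L^2(\bbR)$ we can write $\widetilde T=\mathsf I\,\rme^{-\alpha\mathsf S}$. Here $\mathsf S=\sqrt{-\partial_x^2}$, and $\mathsf Ih(x)=|x|^{-1}h(-1/x)$ is a self-adjoint involution. The leading eigenfunction $k=h_0/\jp x$ lies in $L^2$, and $\rme^{-\alpha\mathsf S}k$ is the corresponding left eigenfunction. Differentiating the eigenvalue equation gives
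\[
\frac{\rmd\log\Lambda}{\rmd\alpha}=-\frac{\jp{k,\mathsf S\,\rme^{-\alpha\mathsf S}k}}{\jp{k,\rme^{-\alpha\mathsf S}k}}<0\,.
\]

The implicit function theorem now gives an analytic curve $\gamma_c(E)$ through $(0,\gamma_*)$ on which $\Lambda=1$. Near this curve, $\log\Lambda=\alpha_1(E)\,\delta\,(1+O(\delta))$ with $\alpha_1>0$ analytic. For $\delta>0$ it follows that
\[
R=\frac{q(E)}{\sqrt\delta}+O(\sqrt\delta)\,,\qquad q(E):=\frac{\pi\,\sigma(E,\gamma_c(E))}{\sqrt{2\alpha_1(E)}}\,.
\]
The constants in Theorem~\ref{t:crit} are uniform for $\gamma$ in a compact subset of $(0,\infty)$. This proves the first assertion.

If $\gamma_c$ were constant, then by analyticity $\Lambda(\cdot,\gamma_*)$ would equal $1$ on all of $\bbR$, contradicting~\eqref{e:Lb}. So the zeros of $\gamma_c'$ are isolated, and we may decrease $E_1$ to exclude all of them except possibly $0$. At $\gamma=\gamma_c(E_c)$ we then have $\delta=\gamma_c'(E_c)(E-E_c)(1+O(|E-E_c|))$, which gives the last assertion.
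\end{proof}

\end{document}
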